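\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
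\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Sharp Threshold for Euler From Quantum $N$-Body]{The sharp
$(N,\hbar)$ threshold for the derivation of the compressible Euler equation
from quantum many-body dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ bosons in three dimensions with the repulsive pair interaction
$N^{3\beta-1}V(N^{\beta}x)$, where $0<\beta<1$ and $V(0)>0$. We derive the
compressible Euler equation with coupling constant $\int V$, for as long as its
solution is smooth, in the range $N^{-\min\{\beta,(1-\beta)/2\}}\ll\hbar\ll1$.
The only assumption on the data is that the modulated energy tends to zero.
The range is optimal: outside of it the statement is false for every $V$ if
$\beta>1/3$, and for every $V$ whose Fourier transform changes sign if
$\beta\le1/3$. We also reach the threshold itself when $\beta>1/3$. There the
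pressure is given by the scattering length. In the Gross--Pitaevskii scaling
this yields the Euler equation whenever the gas parameter tends to zero,
however slowly.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A fluid equation can describe a system of particles only when the microscopic
scales of the system are suitably separated. A derivation from first principles
thus has two tasks: to prove convergence, and to find the parameters for which
convergence is true. Chen, Shen, Wu and Zhang \cite{CSWZ} carried out the first
task for bosons with a short-range repulsion, when the particle number $N$ is
doubly exponentially large in $1/\hbar$. They asked for the sharp threshold
between $N$ and $\hbar$. The purpose of this paper is to find it.

We study symmetric, normalized solutions $\psi(t)\in H^1(\R^{3N})$ of
\begin{equation}\label{schr}
i\hbar\partial_t\psi=H\psi,\qquad
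H=-\frac{\hbar^2}{2}\sum_{j=1}^N\Delta_j+\frac1N\sum_{j<k}V_R(x_{jk}).
\end{equation}
Here $x_{jk}=x_j-x_k$, $V_R=R^{-3}V(\cdot/R)$, and $V\ge0$ is an even Schwartz
function with $b_0=\int V>0$. The range $R$ is a free parameter; the model of
\cite{CSWZ} is $R=N^{-\beta}$. The mass, momentum and interaction densities are
\[
\rho_N=\int|\psi|^2,\qquad J_N=\hbar\im\int\overline\psi\,\nabla_1\psi,\qquad
P_N=\frac{N-1}{N}\int V_R(x_{12})|\psi|^2,
\]
where the integrals are over $x_2,\dots,x_N$. Two numbers govern the problem:
\begin{equation}\label{param}
\ve=\frac R\hbar,\qquad \mu=\frac1{N\hbar^2R}.
\end{equation}
The first compares the range with the healing length, which is of order $\hbar$.
The second is the strength of a single collision. The effective coupling is
\begin{equation}\label{bmu}
b(\mu)=\min\Big\{\int\mu^{-1}|\nabla f|^2+Vf^2:\ 1-f\in\dot H^1(\R^3)\Big\},
\end{equation}
that is, $4\pi N\hbar^2$ times the scattering length. The minimizer is even,
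satisfies $0\le f<1$, and solves $-\Delta f+\mu Vf=0$. Hence
$1-f=\frac{\mu}{4\pi|x|}*(Vf)$ and $b(\mu)=\int Vf$. For bounded $\mu$ this gives
\begin{equation}\label{scat}
|\nabla^i(1-f)|\le C\mu(1+|x|)^{-1-i}\quad(i=0,1,2),\qquad 0<b_0-b(\mu)\le C\mu .
\end{equation}

The limiting equation is the compressible Euler equation with a constant $b>0$,
\begin{equation}\label{euler}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_tu+(u\cdot\nabla)u+b\nabla\rho=0 .
\end{equation}
By a solution we mean one with $\rho\ge0$, $\int\rho=1$ and
$(\rho,u)\in C([0,T];H^{\alpha-1}\times H^\alpha)$ for some $\alpha>9/2$.
With $D_j=-i\hbar\nabla_j-u(t,x_j)$, the modulated energy is
\begin{equation}\label{M}
\cM(t)=\frac12\|D_1\psi\|_{L^2}^2+\frac12\int P_N-b\int\rho\rho_N+\frac b2\int\rho^2 .
\end{equation}

\subsection{Statement of the Main Theorem}

\begin{theorem}\label{thm:main}
Assume $V(0)>0$, fix $\mu_0\ge1$, and let $(\rho,u)$ solve \eqref{euler} on
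$[0,T]$. Suppose that $R\le\hbar\le1$, $\mu\le\mu_0$ and $\cM(0)\le1$. Put
\[
\cD=\max\{\cM(0),0\}+\hbar^2+\ve^{1/10}+|b(\mu)-b| .
\]
Then for all $t\in[0,T]$,
\begin{align}
|\cM(t)|+\|\rho_N-\rho\|_{L^1+L^2}^2+\|J_N-\rho u\|_{L^1}^2&\le C\cD,\label{a}\\
\|\rho_N-\rho\|_{L^2}^2+\|J_N-\rho u\|_{L^{4/3}}^2&\le C(\cD+\ve^{3/10}\hbar^{-3}),\label{b}\\
\|P_N-b\rho^2\|_{L^1}^2&\le C(\cD+\mu^{1/3}).\label{c}
\end{align}
The constant depends only on $V$, $\mu_0$, $b$, $T$ and the norms of $(\rho,u)$.
\end{theorem}

For $R=N^{-\beta}$, Theorem \ref{thm:main} gives the first half of the following
dichotomy. We write $\widehat V(k)=\int V(x)\cos(k\cdot x)\,dx$.

\begin{theorem}\label{thm:sharp}
Let $V(0)>0$, $0<\beta<1$, $R=N^{-\beta}$, $b=b_0$ and $\hbar=\hbar_N\to0$. Put
$\beta_*=\min\{\beta,\frac{1-\beta}2\}$.

$(i)$ Suppose $\hbar N^{\beta_*}\to\infty$. For every solution of \eqref{euler}
and all data with $\cM(0)\to0$,
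\[
(\rho_N,J_N,P_N)\to(\rho,\rho u,b_0\rho^2)\quad\text{in }L^\infty([0,T];L^1(\R^3)).
\]

$(ii)$ Suppose $\liminf\hbar N^{\beta_*}<\infty$, and that either $\beta>1/3$ or
$\widehat V$ takes a negative value. Then there are a solution of \eqref{euler}
on some interval $[0,T]$ and, along a subsequence, data with $\cM(0)\to0$ and
$(\rho_N,J_N)(0)\to(\rho,\rho u)(0)$ in $L^1$, such that $(\rho_N,J_N)(T)$ does
not converge to $(\rho,\rho u)(T)$ in the sense of distributions.
\end{theorem}

The condition $V(0)>0$ can be dropped in a smaller range.

\begin{theorem}\label{thm:zero}
Let $b=b_0$, and replace the hypothesis $V(0)>0$ of Theorem \ref{thm:main} by
\[
\|H\psi(0)\|_{L^2}\le E_2N,\qquad \nu:=\mu+E_2^2R\hbar^{-4}\le1/4 .
\]
Then \eqref{a}--\eqref{c} hold with $\cD+\nu^{1/5}$ in place of $\cD$.
\end{theorem}

Data with $\cM(0)\to0$ exist for every solution of \eqref{euler}, rotational or
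not (Proposition \ref{prop:data}). If $b=b_0$ and $\psi(0)=\phi^{\otimes N}$,
Young's inequality gives
\begin{equation}\label{product}
2\cM(0)\le\|(-i\hbar\nabla-u(0))\phi\|_{L^2}^2+b_0\big\||\phi|^2-\rho(0)\big\|_{L^2}^2 .
\end{equation}
The right side is the quantity assumed to be $O(\hbar^2)$ in \cite{CSWZ}. For
such data all the norms in Theorem \ref{thm:main} are $O(\hbar)$ once $N$ exceeds
a fixed power of $1/\hbar$.

We now compare with earlier work. The theorem of \cite{CSWZ} requires $\beta<2/5$
and $N$ doubly exponential in $1/\hbar$. Its data are asymptotically factorized
in a Hilbert--Schmidt sense and have $(\ln N)^{100}$ bounded energy moments, a
hypothesis of a different kind from $\cM(0)\to0$. The best previous range is due
to Chen, Shen and Zhang \cite{CSZ}, who also allow a Coulomb interaction. They
treat $0<\beta<1$ and radial, compactly supported $V\ge0$, assuming $\cM(0)\to0$,
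a bounded second energy moment, and
\[
\hbar\gg N^{-\min\{(1-\beta)/6,\ \beta/12,\ 1/40\}} .
\]
Theorem \ref{thm:sharp} replaces this exponent by the optimal one, which equals
$1/3$ at $\beta=1/3$, and needs no second moment. In the range of \cite{CSZ} both
$\nu$ and $\ve^{3/10}\hbar^{-3}$ tend to zero. So in the absence of the Coulomb
term, Theorem \ref{thm:zero} recovers their convergence statement for all the
potentials they allow.

Theorem \ref{thm:main} also covers the threshold. If $\beta>1/3$ and
$\hbar^2N^{1-\beta}\to1/\mu_*\in(0,\infty)$, the limit is \eqref{euler} with
$b=b(\mu_*)<b_0$. The Gross--Pitaevskii scaling $R=1/(N\hbar^2)$, or $\mu=1$, was
studied by Chong, Shen and Zhang \cite{ChSZ}, who left polynomially small $\hbar$
as an open problem. There $\ve=1/(N\hbar^3)$ and $NR^3=\ve^2$. We therefore obtain
the convergence of mass and momentum for all $N^{-1/3}\ll\hbar\ll1$, which is the
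whole dilute regime. Bose--Einstein condensation is neither assumed nor used.

Some questions remain. We do not treat hard spheres or unbounded $\mu$, although
\cite{ChSZ} allows $\mu$ to grow logarithmically in its range of $\hbar$. We do
not decide whether the threshold is necessary when $\beta\le1/3$ and
$\widehat V\ge0$. The data in Theorem \ref{thm:sharp}$(ii)$ are not factorized.
The exponents in the error terms are not optimized.

The modulated energy method goes back to Brenier \cite{Bre}. It was applied to
the Gross--Pitaevskii equation by Lin and Zhang \cite{LZ} and to $N$-body Coulomb
dynamics by Golse and Paul \cite{GP}. The functional \eqref{M} and its evolution
identity are those of \cite{CSZ}. For fermions, Nachtergaele and Yau \cite{NY}
derived Euler equations under assumptions on the dynamics.

\subsection{Outline of the Proof}

The argument of \cite{CSZ} controls $d\cM/dt$ through two-body regularity of
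$\psi$, which costs powers of $\hbar$. We use no regularity beyond the energy.
For small $\delta$, the combination $\cM-\delta\,d\cM/dt$ is itself a modulated
energy, for a slightly deformed Hamiltonian. Gronwall's inequality thus follows
from a lower bound of ground state type. Section \ref{sec:red} makes this
reduction.

We prove the lower bound on Neumann boxes smaller than the healing length, after
the method of Dyson \cite{Dys} and Lieb and Yngvason \cite{LY}. In a box with few
particles first order perturbation theory applies. A box with many particles has
so much excess energy that no precise estimate is needed. Section \ref{sec:tools}
contains these tools, and Section \ref{sec:weak} settles the case of small $\mu$.

When $\mu$ is of order one this is not enough. The deformation changes the
scattering solution, and the static argument leaves an error $\delta^2$. In
Section \ref{sec:strong} we remove the responsible cross term by showing that it
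is almost the time derivative of a small observable. Corrections built from the
pair correlation are familiar from the derivation of the Gross--Pitaevskii
equation \cite{ESY,Pic,BOS}. Ours is built from the linearized scattering
equation and acts on isolated pairs only, so that its errors are controlled by
the energy per particle.

Section \ref{sec:sharp} constructs initial data and proves Theorem
\ref{thm:sharp}. Theorem \ref{thm:zero} is proved in Appendix \ref{sec:zero}.

\section{The Modulated Energy: Reduction to Functional Inequalities}\label{sec:red}

We write $\E[g]=\int g|\psi|^2$, $\Omega(z)=(1+|z|)^{-4}$ and
$\Omega_s=s^{-3}\Omega(\cdot/s)$. Let
\[
\cK=\frac1{2N}\sum_j\|D_j\psi\|_{L^2}^2,\qquad
\cV=\frac1{N^2}\E\sum_{j<k}V_R(x_{jk}),\qquad
\cI[g]=\int g\Big(\rho\rho_N-\frac{\rho^2}2\Big).
\]
With $\cE=\cK+\cV$ we have $\cM=\cE-\cI[b]$, and $|\cI[g]|\le C\|g\|_{L^\infty}$.
The stress is
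\[
\cS=\frac1N\sum_j\re\int\overline{D_j\psi}\cdot\nabla u(x_j)D_j\psi
-\frac1{N^2}\E\sum_{j<k}(u(x_j)-u(x_k))\cdot\nabla V_R(x_{jk}).
\]
The assumption $\cM(0)\le1$ and the conservation of energy give, for all $t$,
\begin{equation}\label{energy}
E_N:=N^{-1}\langle\psi,H\psi\rangle\le C,\qquad \cE\le C,\qquad
\|\nabla\sqrt{\rho_N}\|_{L^2}\le C/\hbar .
\end{equation}

Given $\ell>0$, consider a grid of cubes $Q$ of side $\ell$, translated by a
uniformly distributed vector. Let $\Av$ be the average over the translation. Let
$(g)_Q$ be the mean of $g$ on $Q$, let $\Pi g$ equal $(g)_Q$ on each $Q$, and put
\[
\cN=\Av\|\Pi(\rho_N-\rho)\|_{L^2}^2 .
\]
In the next two propositions $V(0)>0$ and $\ve$ is small. The side
$\ell\le\hbar\ve^{3/10}$ depends only on $N,\hbar,R$ and is chosen in the proofs.
Inequalities \eqref{weak} and \eqref{key} are static: they hold for every
symmetric normalized $\psi$ obeying \eqref{energy}, and do not use \eqref{euler}.

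\begin{proposition}\label{prop:weak}
Let $\mu\le1$. There is $\delta_1>0$ such that, for every measurable real kernel
with $|W(x,y)|\le\delta_1\Omega_R(x-y)$,
\begin{equation}\label{weak}
\tfrac34\cK+\cV+\cW\ge\cI[b_0+w]+c\,\cN-C(\mu^{1/3}+\ve^{1/10}),
\end{equation}
where $\cW=\frac1{2N^2}\E\sum_{j\ne k}W(x_j,x_k)$ and $w(y)=\int W(x,y)\,dx$.
\end{proposition}

\begin{proposition}\label{prop:key}
Let $\mu\le\mu_0$. There are $\delta_0>0$ and a quadratic functional $\cL$ of
$\psi$ such that, for $0\le\delta\le\delta_0$,
\begin{equation}\label{key}
\cE+\delta(\cS-\cL)\ge\cI\big[b(\mu)(1+\delta\dv u)\big]+c\,\cN-C\ve^{1/10},
\end{equation}
and such that, along solutions of \eqref{schr},
\begin{equation}\label{Lsmall}
\Big|\int_0^t\cL\,dt'\Big|\le C\ve^{1/10},\qquad 0\le t\le T.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\ve$ is bounded below, the estimates follow from \eqref{energy} and
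$\|\rho_N\|_{L^2}^2\le C\hbar^{-3}$. So let $\ve$ be small.

\emph{Step 1: the modulated energy.}
We have $\cE=E_N-\int u\cdot J_N+\frac12\int|u|^2\rho_N$. The continuity equation
$\partial_t\rho_N+\dv J_N=0$ and the momentum balance
\begin{align*}
\int\varphi\cdot\partial_tJ_N
={}&\hbar^2\re\int\nabla_1\overline\psi\cdot\nabla\varphi(x_1)\nabla_1\psi
-\frac{\hbar^2}4\int\rho_N\Delta\dv\varphi\\
&-\frac1{N^2}\E\sum_{j<k}(\varphi(x_j)-\varphi(x_k))\cdot\nabla V_R(x_{jk})
\end{align*}
give
\[
\frac{d\cE}{dt}=-\cS-\int(\partial_tu+u\cdot\nabla u)\cdot(J_N-\rho_Nu)
+\frac{\hbar^2}4\int\rho_N\Delta\dv u .
\]
The computation is valid for $H^2$ data and extends to $H^1$ by density. By
\eqref{euler},
$\frac d{dt}\cI[b]=b\int\nabla\rho\cdot(J_N-\rho_Nu)-\cI[b\dv u]$. Therefore
\begin{equation}\label{evol}
\frac{d\cM}{dt}=-\cS+\cI[b\dv u]+\frac{\hbar^2}4\int\rho_N\Delta\dv u .
\end{equation}
Put $\eta=\ve^{1/10}+|b-b(\mu)|$. Using \eqref{key} with $\delta=0$, and then with
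$\delta=\delta_0$, we get
\begin{equation}\label{gron}
\cM+C\eta\ge c\,\cN\ge0,\qquad
\frac{d\cM}{dt}\le\frac{\cM+C\eta}{\delta_0}-\cL+C\hbar^2 .
\end{equation}
Integrating in time and using \eqref{Lsmall} and Gronwall's inequality, we obtain
$|\cM|+\cN\le C\cD$.

\emph{Step 2: mass and momentum.}
Choose a grid with $\|\Pi(\rho_N-\rho)\|_{L^2}^2\le C\cD$. Poincar\'e's inequality
and \eqref{energy} give
\begin{equation}\label{poin}
\|\rho_N-\Pi\rho_N\|_{L^1}\le C\ell/\hbar,\qquad
\|\rho-\Pi\rho\|_{L^2\cap L^\infty}\le C\ell .
\end{equation}
This proves the density bound in \eqref{a}. Next,
\[
|D_1\psi|^2=\hbar^2\big|\nabla_1|\psi|\big|^2+|\re(\overline\psi D_1\psi)|^2/|\psi|^2 .
\]
Apply Cauchy--Schwarz to the last term, and apply \eqref{key} with $\delta=0$ to
$|\psi|$ and the velocity $0$. This gives
\begin{equation}\label{mom}
\int\frac{|J_N-\rho_Nu|^2}{\rho_N}\le2(\cM+C\eta)\le C\cD .
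\end{equation}
Since $u\in L^2\cap L^\infty$, \eqref{a} follows.

For \eqref{b}, let $g=\sqrt{\rho_N}$ and $t_Q=\|\nabla g\|_{L^2(Q)}^2$. By the
Poincar\'e and Sobolev inequalities,
\[
\|g^2-(g)_Q^2\|_{L^2(Q)}^2\le C\big((\rho_N)_Q\,\ell^2t_Q+\ell t_Q^2\big)
\le C\big(\ell^2t_Q+\ell^3(\rho_N-\rho)_Q^2+\ell t_Q^2\big).
\]
Summing over $Q$ yields
$\|\rho_N-\Pi\rho_N\|_{L^2}^2\le C(\cD+\ell\hbar^{-4})$, which gives the density
bound in \eqref{b}. The momentum bound follows from it and from
$\|J_N-\rho_Nu\|_{L^{4/3}}^2\le C\cD\|\rho_N\|_{L^2}$, a consequence of
\eqref{mom} and H\"older's inequality.

\emph{Step 3: pressure.}
For $\mu>1$, \eqref{c} follows from \eqref{energy}. For $\mu\le1$, use
\eqref{weak} with $W=c\,\theta(y)V_R(x-y)$, where $\theta$ is any measurable
function with $|\theta|\le1$. We find
\[
\|P_N-2b_0\rho\rho_N+b_0\rho^2\|_{L^1}\le C(\cD+\mu^{1/3}).
\]
Together with \eqref{a} and \eqref{scat}, this proves \eqref{c}.
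\end{proof}

\section{A Tool Box of Local Energy Estimates}\label{sec:tools}

In Sections \ref{sec:tools}--\ref{sec:strong} we assume $V(0)>0$ and fix
$r_0\in(0,1)$ with $V\ge V(0)/2$ on $\{|z|\le r_0\}$. We often use the diamagnetic
inequality $\hbar|\nabla_j|\psi||\le|D_j\psi|$.

\subsection{Counting Pairs}

\begin{lemma}\label{lem:one}
Let $\Lambda$ be a cube of side $s$ or a ball of radius $s$, with $s\ge r_0R/2$,
and let $x_0\in\Lambda$. Then
\[
\frac1{Ns^3}\int_\Lambda|\phi|^2\le
C\int_\Lambda\mu\hbar^2|\nabla\phi|^2+\frac1NV_R(x-x_0)|\phi|^2 .
\]
\end{lemma}

\begin{proof}
On $\Lambda\cap B(x_0,r_0R)$, a set of measure comparable to $R^3$, we have
$V_R(x-x_0)\ge cR^{-3}$. Integrate
$|(\phi)_\Lambda|^2\le2|\phi|^2+2|\phi-(\phi)_\Lambda|^2$ over this set, and use
$\|\phi-(\phi)_\Lambda\|_{L^6}\le C\|\nabla\phi\|_{L^2}$. This gives
\[
|(\phi)_\Lambda|^2\le C\int_\Lambda V_R(x-x_0)|\phi|^2+CR^{-1}\|\nabla\phi\|_{L^2}^2 .
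\]
Also
$s^{-3}\|\phi\|_{L^2}^2\le|(\phi)_\Lambda|^2+Cs^{-1}\|\nabla\phi\|_{L^2}^2$.
Divide by $N$ and use $1/(NR)=\mu\hbar^2$.
\end{proof}

For a cube $\Lambda$, let $n_\Lambda$ be the number of particles in $\Lambda$, and
define the following function on $\R^{3N}$:
\[
e_\Lambda=\frac12\sum_{x_j\in\Lambda}|D_j\psi|^2
+\frac1N\sum_{j<k:\ x_j,x_k\in\Lambda}V_R(x_{jk})|\psi|^2 .
\]
The next lemma is a quantum form of superstability, in the sense of Ruelle
\cite{Rue}.

\begin{lemma}\label{lem:cube}
Let $\Lambda$ be a cube of side $s\ge R$. Let $g\ge0$ be a function on $\R^{3N}$
which does not change when the particles in $\Lambda$ move inside $\Lambda$. Then
\[
\frac1{Ns^3}\E\big[g\,n_\Lambda(n_\Lambda-1)\big]\le C\int g\,e_\Lambda .
\]
\end{lemma}

\begin{proof}
Fix the labels of the particles in $\Lambda$ and the positions of all the others.
We may then take $g=1$ and work with $|\psi|$ on $\Lambda^n$, where $n\ge2$. Let
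$m=\lfloor(n/2)^{1/3}\rfloor$, so that $n/16\le m^3\le n/2$.

Suppose $s/m\ge r_0R/2$. Divide $\Lambda$ into $m^3$ equal cubes. In every
configuration, at least $n/2$ particles share their small cube with another one.
Apply Lemma \ref{lem:one} in the variable $x_j$, on each small cube that contains
some other particle, and sum over $j$. The left sides add up to at least
$\frac n2\frac{m^3}{Ns^3}\int|\psi|^2$, as required.

Otherwise, divide $\Lambda$ into $m_1^3$ equal cubes, with
$m_1=\lceil2s/(r_0R)\rceil\le m$. Their diameter is less than $r_0R$. At least
$n^2/m_1^3-n\ge n^2/(2m_1^3)$ ordered pairs share a small cube. Hence
$\sum_{j<k}V_R(x_{jk})\ge cn^2/s^3$ pointwise.
\end{proof}

Let $\cC_s$ be the family of cubes $s(i+[0,2)^3)$, $i\in\mathbb Z^3$. Every point
lies in eight of them, and every set of diameter at most $s$ lies in one. We also
have
\begin{equation}\label{dyadic}
\Omega_R(z)\le C\,\frac Rs\,\frac1{s^3}
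\quad\text{for the least } s\in\{R,2R,4R,\dots\}\text{ with }|z|\le s .
\end{equation}
Summing Lemma \ref{lem:cube} over $\cC_s$, and then over dyadic $s$, we get for
all $s\ge R$
\begin{equation}\label{pairs}
\begin{gathered}
\E\,\#\{j\ne k:|x_{jk}|\le s\}\le CN^2s^3\cE,\qquad
\E\sum_{j\ne k}\Omega_R(x_{jk})\le CN^2\cE,\\
\E\sum_{j\ne k}\Omega_R(x_{jk})\one(|x_{jk}|>s)\le CN^2\frac Rs\cE .
\end{gathered}
\end{equation}

\subsection{Good and Bad Boxes}

From now on
\begin{equation}\label{scales}
r=\hbar\ve^{7/10},\qquad \hbar\ve^{2/5}\le\ell\le\hbar\ve^{3/10},\qquad N\ell^3\ge1 .
\end{equation}
Thus $r$, $R/r$, $r/\ell$ and $\ell/\hbar$ are all at most $\ve^{3/10}$. For a
cube $Q$ of the grid, let $Q^\circ$ be the set of its points at distance at least
$10r$ from $\partial Q$. A given point misses $\bigcup Q^\circ$ for a fraction
$O(r/\ell)$ of the translations. Put $p_Q=n_Q/(N\ell^3)$. In a given
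configuration, call $Q$ \emph{good} if $p_Q\le K$ and \emph{bad} otherwise. The
constant $K\ge1$ is fixed in the next proof.

\begin{lemma}\label{lem:box}
Let $\fb$ be measurable with $b(\mu_0)/2\le\fb\le2b_0$. Let $s\in\{R,r\}$ and
assume $\tau:=\ell^3/(\hbar^2s)\le1$. Let $Z(x,y)$ vanish for $|x-y|>r$ and satisfy
\[
|Z(x,y)|\le C\Omega_s(x-y),\qquad \Big|\int Z(x,y)\,dx-\fb(y)\Big|\le C\ve^{3/10}.
\]
Let $\iota_{jk}:\R^{3N}\to\{0,1\}$ be independent of $x_j$, and put
$\omega=N^{-1}\E\,\#\{k:\iota_{jk}=0\text{ for some }j\}$. Define
\[
\cZ=\frac1N\sum_Q\int\Big(\frac12\one_{Q\ \rm bad}\,e_Q+
\frac{\one_{Q\ \rm good}}{2N}\sum_{j\ne k}\iota_{jk}\one_{Q^\circ}(x_k)Z(x_j,x_k)|\psi|^2\Big).
\]
Then
\[
\Av\cZ\ge\cI[\fb]+c\,\cN-C\Big(\sqrt\tau+\frac1{N\ell^3}+\omega+\ve^{3/10}\Big).
\]
\end{lemma}

\begin{proof}
Write $\phi=(\phi)_Q+\phi'$ and use $\|\phi'\|_{L^6}\le C\|\nabla\phi\|_{L^2}$.
For real $U$ we get, with all norms taken on $Q$,
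\begin{equation}\label{avg}
\Big|\int_Q(U-(U)_Q)|\phi|^2\Big|\le C\|U\|_{L^{3/2}}\|\nabla\phi\|_{L^2}^2
+C\ell^{-3/2}\|U\|_{L^{6/5}}\|\phi\|_{L^2}\|\nabla\phi\|_{L^2}.
\end{equation}
Fix all variables except $x_j\in Q$, and suppose that $Q$ is good. The function
\[
U(x)=\frac1{2N}\sum_{k\ne j}\iota_{jk}\one_{Q^\circ}(x_k)Z(x,x_k)
\]
is supported in $Q$ and has at most $KN\ell^3$ nonzero terms. Hence
$\|U\|_{L^{3/2}}\le C\tau\hbar^2$ and
$\ell^{-3/2}\|U\|_{L^{6/5}}\le C\sqrt\tau\,\hbar$. By \eqref{avg} and
\eqref{energy}, the contribution of the good cubes to $\cZ$ equals
\[
\frac1{2N^2\ell^3}\sum_Q\E\Big[\one_{Q\ \rm good}\sum_{j\ne k}
\one_Q(x_j)\iota_{jk}\one_{Q^\circ}(x_k)\int Z(x,x_k)\,dx\Big]+O(\sqrt\tau).
\]
Here each $k$ has at most $KN\ell^3$ partners $j$. So we may replace
$\iota_{jk}$ by $1$, $Q^\circ$ by $Q$, and the integral by $\fb(x_k)$, at an
average cost $C(\omega+\ve^{3/10})$. By \eqref{avg} in the variable $x_k$ with
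$U=\fb$, replacing $\fb(x_k)$ by $(\fb)_Q$ costs $C\ell/\hbar$. Replacing
$n_Q(n_Q-1)$ by $n_Q^2$ costs $C/(N\ell^3)$. What remains is
\[
\frac12\sum_Q\ell^3(\fb)_Q\,\E[\one_{Q\ \rm good}\,p_Q^2].
\]

A bad cube has $n_Q\ge2$. By Lemma \ref{lem:cube}, the bad cubes contribute at
least $c_1\sum_Q\ell^3\E[\one_{Q\ \rm bad}\,p_Q^2]$, with $c_1>0$ independent of
$K$. Take $K=1+(1+4b_0/c_1)\sup\rho$. Then
\[
\Big(\tfrac12(\fb)_Q\one_{Q\ \rm good}+c_1\one_{Q\ \rm bad}\Big)p_Q^2
\ge(\fb)_Q\Big((\rho)_Qp_Q-\tfrac12(\rho)_Q^2\Big)+c\,\big(p_Q-(\rho)_Q\big)^2 .
\]
Multiply by $\ell^3$, take expectations, and sum over $Q$. Since
$\E p_Q=(\rho_N)_Q$, the first term on the right gives $\cI[\fb]+O(\ell/\hbar)$, by
\eqref{poin}. By Jensen's inequality the second gives at least
$c\|\Pi(\rho_N-\rho)\|_{L^2}^2$.
\end{proof}

\section{Weak Coupling: A Static Estimate}\label{sec:weak}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
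Take $\tau=\max\{\mu^{2/3},\ve^{1/5}\}$ and $\ell=\hbar(\tau\ve)^{1/3}$. Then
\[
\ell^3/(\hbar^2R)=\tau,\qquad N\ell^3=\tau/\mu\ge\mu^{-1/3},
\]
and \eqref{scales} holds. Call an ordered pair $(j,k)$ \emph{interior to} $Q$ if
$x_k\in Q^\circ$ and $|x_{jk}|\le r$. By \eqref{pairs}, the pairs that are interior
to no cube contribute $O(r/\ell+R/r)$ to $\cW$, on average over the grids.

Consider the pairs interior to a bad cube $Q$. In \eqref{dyadic} they involve only
scales $s<2r$. A cube of $\cC_s$ containing such a pair lies in $Q$. Lemma
\ref{lem:cube} with $g=\one_{Q\ \rm bad}$ bounds their contribution to $\cW$ in
absolute value by $C\delta_1N^{-1}\int\one_{Q\ \rm bad}\,e_Q$. Choose $\delta_1$ so
that $C\delta_1\le1/4$ and $|w|\le b_0/2$. Discarding nonnegative terms, we find
\[
\tfrac34\cK+\cV+\cW\ge\Av\cZ-C\ve^{3/10},
\]
where $\cZ$ is formed with $\iota_{jk}=1$ and
$Z(x,y)=(V_R(x-y)+W(x,y))\one(|x-y|\le r)$. Lemma \ref{lem:box} with $s=R$ and
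$\fb=b_0+w$ gives \eqref{weak}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key} for $\mu\le\ve^{3/10}$]
Take $\cL=0$ and
\[
W(x,y)=-\delta\,(u(x)-u(y))\cdot\nabla V_R(x-y).
\]
For small $\delta$ we have $|W|\le\delta_1\Omega_R$ and
$\cE+\delta\cS\ge\frac34\cK+\cV+\cW$. Integration by parts gives
$w=\delta b_0\dv u+O(R)$. Now \eqref{key} follows from \eqref{weak} and
\eqref{scat}.
\end{proof}

\section{Strong Coupling: A Two-body Corrector}\label{sec:strong}

In this section we prove Proposition \ref{prop:key} for
$\ve^{3/10}\le\mu\le\mu_0$. We take $\ell=\hbar\ve^{3/10}$. Since
$N=1/(\mu\hbar^3\ve)$,
\begin{equation}\label{strongscales}
\frac1{N\ell^3}\le\mu_0\ve^{1/10},\qquad Nr^3\le\ve^{4/5},\qquad
\frac{\ell^3}{\hbar^2r}=\ve^{1/5}.
\end{equation}
Put $a=\mu R=1/(N\hbar^2)$, so that $\sqrt{a/r}\le C\ve^{3/20}$. Sesquilinear
forms are antilinear in the first argument.

\subsection{The Two-body Problem}

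Let $B=\{|z|<r\}$ and let $A$ be a real $3\times3$ matrix with $|A|\le C$. On
$H^1(B)$ define
\begin{align*}
q_0(\phi,\phi')&=\int_B\hbar^2\nabla\overline\phi\cdot\nabla\phi'
+N^{-1}V_R\,\overline\phi\phi',\\
q_1(\phi,\phi')&=\int_B\hbar^2\nabla\overline\phi\cdot(A+A^{\mathsf T})\nabla\phi'
-N^{-1}(Az\cdot\nabla V_R)\,\overline\phi\phi',
\end{align*}
and write $q_i(\phi)=q_i(\phi,\phi)$. Let $F=f(\cdot/R)$, where $f$ is the
minimizer in \eqref{bmu}. Then $(-\hbar^2\Delta+N^{-1}V_R)F=0$ and
$|\nabla^i(1-F)|\le Ca(R+|z|)^{-1-i}$ for $i\le2$.

Fix a radial cutoff $0\le\theta\le1$ in $C_c^\infty(B)$, equal to $1$ for
$|z|\le r/2$, with $|\nabla\theta|\le C/r$. Put $\xi=\theta/\int\theta$ and
\[
m(\phi)=\int_B\xi\phi,\qquad \zeta=\theta\,Az\cdot\nabla F,\qquad
\Theta\phi=m(\phi)\zeta,\qquad q_2(\phi)=2\re q_0(\Theta\phi,\phi).
\]
Lemma \ref{lem:one} and \eqref{dyadic} give
\begin{equation}\label{ball}
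\frac1N\int_B\Omega_R|\phi|^2+\frac1{Nr^3}\int_B|\phi|^2+\frac{|m(\phi)|^2}N
\le Cq_0(\phi).
\end{equation}
Since $q_0(F)+q_0(\zeta)\le C/N$, it follows that
\begin{equation}\label{q12}
|q_1(\phi)|+|q_2(\phi)|\le Cq_0(\phi).
\end{equation}

\begin{lemma}\label{lem:two}
For $\delta\ge0$ small enough,
\[
(q_0+\delta q_1-\delta q_2)(\phi)\ge
\frac{b(\mu)(1+\delta\tr A)}{N|B|}\int_B|\phi|^2-C\ve^{3/20}q_0(\phi).
\]
\end{lemma}

\begin{proof}
Write $\phi=mF+g$ with $m=m(\phi)$. By \eqref{ball}, $q_0(g)\le Cq_0(\phi)$. Since
$q_0(\zeta,F)=0$, the left side equals
\begin{equation}\label{expand}
\begin{split}
&|m|^2(q_0+\delta q_1)(F)+(q_0+\delta q_1)(g)\\
&\qquad+2\re\overline m\,\big[q_0(F,g)+\delta\big(q_1(F,g)-q_0(\zeta,g)\big)\big].
\end{split}
\end{equation}
The second term is nonnegative by \eqref{q12}.

For the first term, integrate at first over $\R^3$ instead of $B$. Then
$q_0(F)=b(\mu)/N$. By minimality, the derivative of $q_0(F(e^{tA}\cdot))$ vanishes
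at $t=0$. After a change of variables this says $q_1(F)=(\tr A)\,q_0(F)$. The
region outside $B$ contributes $O(R/(Nr))$. So the first term is
$N^{-1}|m|^2\big(b(\mu)(1+\delta\tr A)+O(R/r)\big)$.

For the last term, put $\zeta_0=Az\cdot\nabla F$. Applying $Az\cdot\nabla$ to the
equation for $F$ gives
\[
(-\hbar^2\Delta+N^{-1}V_R)\zeta_0
=-\hbar^2\dv\big((A+A^{\mathsf T})\nabla F\big)-N^{-1}(Az\cdot\nabla V_R)F .
\]
Thus $q_0(F,\theta g)=0$ and $q_1(F,\theta g)=q_0(\zeta_0,\theta g)$. The bracket
in \eqref{expand} is therefore
\[
(q_0+\delta q_1)(F,(1-\theta)g)
+\delta\big(q_0(\zeta_0,\theta g)-q_0(\theta\zeta_0,g)\big).
\]
Its integrand vanishes for $|z|<r/2$. Elsewhere it is at most
$C\hbar^2ar^{-2}(|\nabla g|+|g|/r)$. Since $|m(g)|=|m|\,|1-m(F)|\le C|m|a/r$,
Poincar\'e's inequality gives
$\|g\|_{L^2}/r\le C\|\nabla g\|_{L^2}+C|m|ar^{-1/2}$. Hence the last term is at
most
\[
C\sqrt{\frac ar}\,\frac{|m|}{\sqrt N}\,\hbar\|\nabla g\|_{L^2}
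+C\,\frac ar\,\frac{|m|^2}N\le C\sqrt{\frac ar}\,q_0(\phi)
\]
in absolute value. Finally, $\|\phi-m\|_{L^2(B)}\le Cr\|\nabla\phi\|_{L^2(B)}$ and
\eqref{ball} imply
\[
\frac1N\Big||m|^2-\frac1{|B|}\int_B|\phi|^2\Big|\le C\sqrt{\frac ar}\,q_0(\phi).
\qedhere
\]
\end{proof}

\subsection{The Corrector}

For a pair $j<k$ use the coordinates $z=x_j-x_k$, $y=(x_j+x_k)/2$ and
$\hat X=(x_l)_{l\ne j,k}$. The forms $q_i$ and the operator $\Theta$ act in $z$,
with $A$ the Jacobian matrix $\nabla u(t,y)$. Put
\begin{gather*}
d_{jk}=\min_{l\ne j,k}|x_l-y|,\qquad
\chi_{jk}=\int_3^4\one(d_{jk}>\sigma r)\,d\sigma,\\
\cL=\frac1N\sum_{j<k}\int\chi_{jk}\,q_2(\psi)\,dy\,d\hat X .
\end{gather*}
The function $\chi_{jk}$ is independent of $z$ and is $C/r$-Lipschitz.

\begin{proof}[Proof of \eqref{Lsmall}]
Call a pair \emph{active} if $|z|<r$ and $d_{jk}\ge3r$. In any configuration the
active pairs are disjoint, and their midpoints are at least $2r$ apart. In
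particular, by \eqref{energy},
\begin{equation}\label{active}
\frac1N\sum_{j<k}\int\one(d_{jk}\ge3r)
\Big(q_0(\psi)+\|\psi\|_{L^2(B)}^2+\|\hbar\nabla_y\psi\|_{L^2(B)}^2\Big)
\,dy\,d\hat X\le C .
\end{equation}
We have $\|\zeta\|_{L^2}\le Car^{1/2}$ and $\|\xi\|_{L^2}\le Cr^{-3/2}$. So
$\Theta$, $\nabla_y\Theta$ and $\partial_t\Theta$ have norm at most $Ca/r$ on
$L^2(B)$. Let $\cA_{jk}=\chi_{jk}\Theta$, extended by zero outside $B$, and
\[
G=\frac{2\hbar}N\sum_{j<k}\im\langle\cA_{jk}\psi,\psi\rangle .
\]
Then $|G|\le Ca/r$. Both $\cA_{jk}$ and its adjoint preserve $H^1(\R^{3N})$, so
\[
\frac{dG}{dt}=\frac2N\sum_{j<k}
\re\big\langle(\cA_{jk}^*-\cA_{jk})\psi,H\psi\big\rangle+O(a/r)
\]
in the sense of forms. For each pair we split $H$ into three parts.

\emph{The relative part $-\hbar^2\Delta_z+N^{-1}V_R(z)$.} The terms with
$\cA_{jk}$ give exactly $-\cL$. For the adjoint,
$\Theta^*\phi=\langle\zeta,\phi\rangle\xi$ and $q_0(\xi)\le C\hbar^2r^{-5}$. By
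\eqref{ball},
\begin{equation}\label{small}
|q_0(\Theta^*\phi,\phi)|\le C\hbar ar^{-2}\|\phi\|_{L^2(B)}\,q_0(\phi)^{1/2},
\qquad
\hbar ar^{-2}\|\phi\|_{L^2(B)}\le C\sqrt{a/r}\,q_0(\phi)^{1/2}.
\end{equation}
By \eqref{active}, the total contribution is $O(\sqrt{a/r})$.

\emph{The kinetic energy of $y$ and $\hat X$.} The operator $\cA_{jk}^*-\cA_{jk}$
is antisymmetric. So the only terms that survive are those where a derivative
falls on $\chi_{jk}$ or on $A$. Almost everywhere, $\nabla_l\chi_{jk}\ne0$ for at
most one index $l=l(j,k)$, and then $3r\le|x_l-y|\le4r$. The surviving terms are
bounded by
\[
\frac CN\sum_{j<k}\int\one(d_{jk}\ge3r)\,\frac{\hbar a}{r^2}\|\psi\|_{L^2(B)}
\Big(\|\hbar\nabla_y\psi\|_{L^2(B)}+\|\hbar\nabla_{l(j,k)}\psi\|_{L^2(B)}\Big)
\,dy\,d\hat X,
\]
where the last norm is omitted if there is no such index. The midpoints of active
pairs are separated, so each $l$ equals $l(j,k)$ for a bounded number of them. By
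Cauchy--Schwarz, \eqref{small} and \eqref{active}, this part is $O(\sqrt{a/r})$.

\emph{The other potentials.} Those involving neither $j$ nor $k$ commute with
$\cA_{jk}$ and contribute zero. If $d_{jk}\ge3r$ and $z,z'\in B$, then
\[
V_R(y\pm z/2-x_l)\le C\Omega_R(y-x_l)\le C\Omega_R(y+z'/2-x_l).
\]
As active pairs are disjoint, the remaining potentials contribute at most
$C(a/r)N^{-2}\,\E\sum_{j\ne l}\Omega_R(x_{jl})$. This is $O(a/r)$ by \eqref{pairs}.

Thus $dG/dt=-\cL+O(\ve^{3/20})$, and \eqref{Lsmall} follows by integration.
\end{proof}

\subsection{The Corrected Functional Inequality}

\begin{proof}[Proof of \eqref{key}]
Fix $\sigma\in[3,4]$. Define $\cL_\sigma$ like $\cL$, with $\one(d_{jk}>\sigma r)$
in place of $\chi_{jk}$. Since $\cL=\int_3^4\cL_\sigma\,d\sigma$, it suffices to
prove \eqref{key} for $\cL_\sigma$. Call a pair \emph{isolated} if $|z|<r$ and
$d_{jk}>\sigma r$. Write $\sum_{\rm iso}q$ for
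$\sum_{j<k}\int\one(d_{jk}>\sigma r)\,q(\psi)\,dy\,d\hat X$.

\emph{Step 1: splitting off the isolated pairs.}
Put $D^\pm=(D_j\pm D_k)/2$. Then
\[
\tfrac12(|D_j\psi|^2+|D_k\psi|^2)=|D^+\psi|^2+|D^-\psi|^2,\qquad
D^-=-i\hbar\nabla_z-\tfrac12(u(x_j)-u(x_k)).
\]
Let $e'$ be the total energy density $e_{\R^3}$ with the terms
$|D^-\psi|^2+N^{-1}V_R(z)|\psi|^2$ of the isolated pairs removed. For an isolated
pair, replace $D^-$ by $-i\hbar\nabla_z$, $\nabla u(x_j)$ and $\nabla u(x_k)$ by
$A$, and $u(x_j)-u(x_k)$ by $Az$. By \eqref{energy} and \eqref{pairs}, this gives
\[
N\cE=\int e'+\sum_{\rm iso}q_0+O(Nr),\qquad
N\cS=S'+\sum_{\rm iso}q_1+O(Nr),
\]
where
\[
|S'|\le C\int e'+\frac CN\,\E\sum_{j<k\text{ not isolated}}\Omega_R(x_{jk}).
\]

\emph{Step 2: the pairs that are not isolated.}
We claim that for $R\le s\le r/20$,
\begin{equation}\label{noniso}
\frac1{Ns^3}\,\E\,\#\{j<k\text{ not isolated}:|x_{jk}|\le s\}\le C\int e' .
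\end{equation}
If $|x_{jk}|\le s$ and $d_{jk}\le3s$, the pair and a third particle lie in some
$\Lambda\in\cC_{4s}$. This cube has diameter less than $r$. Hence, if
$n_\Lambda\ge3$, none of its particles belongs to an isolated pair. Therefore
$\sum_\Lambda\one(n_\Lambda\ge3)e_\Lambda\le8e'$, and Lemma \ref{lem:cube} bounds
these pairs.

The other pairs have $3s<d_{jk}\le\sigma r$, a condition independent of $z$. For
$|z|\le s$ the two particles are each other's nearest neighbors, and the same is
true of an isolated pair. So these pairs are disjoint from one another and from
the isolated pairs, and their energies $|D^-\psi|^2+N^{-1}V_R(z)|\psi|^2$ add up
to at most $e'$. Apply Lemma \ref{lem:one} to $|\psi|$ on the ball $|z|\le s$, and
use $\hbar|\nabla_z|\psi||\le|D^-\psi|$. This proves \eqref{noniso}.

Now use \eqref{dyadic}, with \eqref{noniso} for $s\le r/20$ and \eqref{pairs} for
larger $s$. We get $|S'|\le C\int e'+CNR/r$. For small $\delta$, therefore,
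\begin{equation}\label{split}
N\big(\cE+\delta(\cS-\cL_\sigma)\big)\ge\frac12\int e'
+\sum_{\rm iso}(q_0+\delta q_1-\delta q_2)-CN\ve^{3/10}.
\end{equation}

\emph{Step 3: boxes.}
Fix a grid. If $y$ lies in a cube $Q$ at distance more than $r$ from
$\partial Q$, then $n_Q$ does not depend on $z\in B$. If in addition $Q$ is good,
we apply Lemma \ref{lem:two} to the pair. By \eqref{active}, the errors sum to
$O(N\ve^{3/20})$. For every other isolated pair we use
$q_0+\delta q_1-\delta q_2\ge q_0/2$, which follows from \eqref{q12}.

The pairs of the first kind contain no particle of a bad cube. So $\frac12\int e'$
and the pairs of the second kind together give at least
$\frac12\sum_Q\int\one_{Q\ \rm bad}\,e_Q-CNr$. Put
\begin{gather*}
\fb=b(\mu)(1+\delta\dv u),\qquad
Z(x,x')=\fb\Big(\frac{x+x'}2\Big)\frac{\one(|x-x'|<r)}{|B|},\\
\iota_{jk}=\one\big(|x_l-x_k|>5r\text{ for all }l\ne j,k\big).
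\end{gather*}
Suppose that $Q$ is good, $x_k\in Q^\circ$, $\iota_{jk}=1$ and $|x_{jk}|<r$. Then
the pair is isolated and of the first kind. Since $Z\ge0$, \eqref{split} implies
\[
\cE+\delta(\cS-\cL_\sigma)\ge\cZ-C\ve^{3/20}
\]
for every grid. By \eqref{pairs}, $\omega\le CNr^3$. Lemma \ref{lem:box} with
$s=r$, together with \eqref{strongscales}, gives \eqref{key}.
\end{proof}

This completes the proofs of Proposition \ref{prop:key} and Theorem
\ref{thm:main}.

\section{Initial Data and Sharpness of the Threshold}\label{sec:sharp}

We write $(\rho^{in},u^{in})=(\rho,u)(0)$.

\subsection{Well-prepared Data}

\begin{proposition}\label{prop:data}
Let $V(0)>0$, $\hbar\to0$, $\ve\to0$ and $\mu\to\mu_*\in[0,\infty)$. Let
$b=b(\mu_*)$, with $b(0)=b_0$. For every solution of \eqref{euler} there are data
with $\cM(0)\to0$.
\end{proposition}

\begin{proof}
By \eqref{gron} it suffices to arrange $\limsup\cM(0)\le0$. Choose finitely many
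real $\phi_i\in C_c^\infty$, supported in disjoint small cubes with centers $y_i$.
We require $\sum\phi_i^2$ to be a probability density, bounded by
$2\sup\rho^{in}$ and close to $\rho^{in}$ in $L^2$. Put
$\phi=\sum\phi_i\,e^{iu^{in}(y_i)\cdot x/\hbar}$. If the approximation is refined
slowly enough as $\hbar\to0$, then
\[
\|\phi\|_{L^\infty}\le C,\qquad |\phi|^2\to\rho^{in}\text{ in }L^2,\qquad
\|(-i\hbar\nabla-u^{in})\phi\|_{L^2}\to0 .
\]
If $\mu_*=0$, take $\phi^{\otimes N}$ and use \eqref{product}.

If $\mu_*>0$, then $NR^3=\ve^2/\mu\to0$, and we use a Jastrow function \cite{Jas}.
Cut off $1-f$ at radius $L$ to get an even $f_L$ with $0\le f_L\le1$, $f_L=1$ for
$|x|\ge L$, and $\int\mu^{-1}|\nabla f_L|^2+Vf_L^2\le b(\mu)+C/L$. Let
$F_L=f_L(\cdot/R)$ and
\[
\Psi_n=\prod_{j\le n}\phi(x_j)\prod_{j<k\le n}F_L(x_{jk}),\qquad
\psi(0)=\Psi_N/\|\Psi_N\|_{L^2}.
\]
The inequality $\prod_k(1-t_k)\ge1-\sum_kt_k$ gives
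$\|\Psi_n\|_{L^2}^2\ge(1-\kappa)\|\Psi_{n-1}\|_{L^2}^2$ for $n\le N$, with
$\kappa=CNL^3R^3$. In an integral that singles out $p\le3$ particles, we may thus
discard the remaining factors $F_L$ that involve them, and integrate out the other
particles, at the cost of a factor $(1-\kappa)^{-p}$. In particular
$\rho_N\le|\phi|^2/(1-\kappa)$, so $\|\rho_N-|\phi|^2\|_{L^1}\le C\kappa$.

The part of $D_1\psi$ where the derivative falls on $\phi$ tends to zero in $L^2$.
In the square of the other part, the three-body terms are at most
$CN^2\hbar^2\|\nabla F_L\|_{L^1}^2\le C_L\ve^2$. The two-body terms and the
potential are estimated by Young's inequality. Letting $L\to\infty$ slowly, we
obtain
\begin{equation}\label{jastrow}
\cE\le\frac{b(\mu_*)}2\int(\rho^{in})^2+o(1),\qquad
\|\rho_N-|\phi|^2\|_{L^1}\to0 .
\end{equation}
Hence $\limsup\cM(0)\le0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

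Here $\ve=1/(\hbar N^\beta)$ and $\mu=1/(\hbar^2N^{1-\beta})$. Both tend to zero
exactly when $\hbar N^{\beta_*}\to\infty$. So $(i)$ follows from Theorem
\ref{thm:main} and \eqref{scat}. Indeed, $\rho_N$ and $\rho$ are probability
densities and $\{\rho(t)\}$ is tight, so convergence in $L^1+L^2$ implies
convergence in $L^1$.

For $(ii)$, pass to a subsequence on which $\hbar N^{\beta_*}$ is bounded. We will
find states with too little internal energy to supply the kinetic energy that the
Euler flow acquires.

\emph{Step 1: states of low internal energy.}
We claim that there are $\kappa_0>0$ and $C_0\ge0$ with the following property.
For every probability density with $\sqrt{\rho^{in}}\in C_c^\infty$ there are
symmetric normalized $\Psi\ge0$, supported in $(\operatorname{supp}\rho^{in})^N$,
whose densities tend to $\rho^{in}$ in $L^1$, and for which
\begin{equation}\label{deficit}
\limsup\frac{\langle\Psi,H\Psi\rangle}N\le
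\Big(\frac{b_0}2-\kappa_0\Big)\int(\rho^{in})^2+C_0 .
\end{equation}

If $\beta>1/3$, then $\mu\ge\mu_1$ for some $\mu_1>0$. Define $\hbar_1\ge\hbar$ by
$N\hbar_1^2R=1/\mu_1$. Then $\hbar_1\to0$ and $R/\hbar_1\to0$. Take the Jastrow
function for $\hbar_1$, with $u^{in}=0$ and $\phi=\sqrt{\rho^{in}}$. Lowering
$\hbar_1$ to $\hbar$ only lowers its energy. So \eqref{jastrow} gives
\eqref{deficit} with $\kappa_0=(b_0-b(\mu_1))/2$ and $C_0=0$.

If $\beta\le1/3$, then $\hbar/R$ is bounded, and $\widehat V(k)<0$ for some
$k\ne0$. Let $\varrho_\vartheta$ be the probability density proportional to
$\rho^{in}(x)\big(1+\frac12\cos(k\cdot x/R+\vartheta)\big)$. The normalizing
constants tend to $1$ uniformly in $\vartheta$. Put
\[
\Psi=\Big(\frac1{2\pi}\int_0^{2\pi}\varrho_\vartheta^{\otimes N}\,d\vartheta\Big)^{1/2}.
\]
Its density tends to $\rho^{in}$ in $L^1$. By the convexity of
$\varrho\mapsto\int|\nabla\sqrt\varrho|^2$, its kinetic energy per particle is at
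most $C|k|^2\hbar^2/R^2+o(1)$ with an absolute constant $C$. Its potential energy
per particle tends to
$\big(\frac{b_0}2+\frac1{16}\widehat V(k)\big)\int(\rho^{in})^2$. This proves the
claim.

\emph{Step 2: an expanding Euler flow.}
We construct a solution with $\sqrt{\rho^{in}}\in C_c^\infty$ and $u^{in}=\nabla S$,
$S\in C_c^\infty$, such that
\begin{equation}\label{expanding}
\frac{b_0}2\int\rho(T)^2+C_0<\kappa_0\int(\rho^{in})^2 .
\end{equation}
Choose $T$ with $b_0(1+T)^{-3}<\kappa_0$. Let $u^{in}=g(|x|)x/|x|$, where $g\ge0$ is
smooth and compactly supported, $g(t)=t$ for $t\le1$, and $g'\ge-1/(2T)$. Then
$I+t\nabla u^{in}\ge1/2$ on $[0,T]$. So $\partial_tv+v\cdot\nabla v=0$ has a smooth
solution on $[0,T]$ with datum $u^{in}$. Its flow dilates the unit ball by the
factor $1+t$.

In the unknowns $(2\sqrt{b_0\rho},u)$, equation \eqref{euler} is a symmetric
hyperbolic system \cite{MUK}, and $(0,v)$ solves it. By Kato's continuity theorem
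\cite{Kat}, all data close to $(0,u^{in})$ in $H^6$ have solutions in
$C([0,T];H^6)$, and these depend continuously on the data. Take
$\rho^{in}=\sigma\rho_0$, where $0\ne\sqrt{\rho_0}\in C_c^\infty$ is supported in
the unit ball. As $\sigma\to0$ we have $u\to v$ in $C([0,T];C^1)$. The continuity
equation then gives
\[
\int\rho(T)^2\Big/\int(\rho^{in})^2\to(1+T)^{-3}.
\]
Fix $\sigma$ so small that
$\frac{b_0}2\int\rho(T)^2\le\frac{\kappa_0}2\int(\rho^{in})^2$. The symmetry
\[
(\rho,u)\mapsto(\lambda^2\rho,\lambda u)(\lambda\lambda't,\lambda'x)
\]
preserves this inequality, with $T$ rescaled. It allows us to make the mass equal
to $1$ and $\int(\rho^{in})^2$ as large as we like. This gives \eqref{expanding}.

\emph{Step 3: failure of convergence.}
Let $E=\frac12\int\rho|u|^2+b_0\rho^2$ be the conserved energy of this solution.
Let $\psi^0$ solve \eqref{schr} with datum $\Psi e^{i\sum_jS(x_j)/\hbar}$, and
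denote its densities and energy per particle by $\rho_N^0$, $J_N^0$, $E_N^0$. At
time $0$ we have $J_N^0=\rho_N^0u^{in}$, so
$(\rho_N^0,J_N^0)(0)\to(\rho,\rho u)(0)$ in $L^1$. By \eqref{deficit} and
\eqref{expanding},
\[
\limsup E_N^0<\frac12\int\rho(T)|u(T)|^2\le E .
\]
Every vector field $\varphi\in C_c^\infty$ satisfies
$\int\varphi\cdot J_N^0-\frac12\int|\varphi|^2\rho_N^0\le E_N^0$. Taking $\varphi$
close to $u(T)$ shows that $(\rho_N^0,J_N^0)(T)$ does not converge to
$(\rho,\rho u)(T)$ in distributions.

It remains to arrange $\cM(0)\to0$. Let $\psi^1(0)$ be a real product state,
supported away from $\operatorname{supp}\rho^{in}$, whose energy per particle
$E_N^1$ satisfies
\[
(1-N^{-1})E_N^0+N^{-1}E_N^1=E .
\]
The required value of $E_N^1$ is of order $N$. It is attained by concentrating a
fixed bump function and using the intermediate value theorem. Put
\[
\psi=(1-N^{-1})^{1/2}\psi^0+N^{-1/2}\psi^1 .
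\]
At time $0$ the two supports are disjoint. Hence $E_N=E$ and
$(\rho_N,J_N)(0)\to(\rho,\rho u)(0)$ in $L^1$, and these facts imply $\cM(0)\to0$.

At time $T$ we have $\|\rho_N-\rho_N^0\|_{L^1}\le CN^{-1/2}$. Moreover
$\int\varphi\cdot J_N=\langle\psi,\mathsf P\psi\rangle$ for the symmetric operator
$\mathsf P=-\frac{i\hbar}2(\varphi(x_1)\cdot\nabla_1+\nabla_1\cdot\varphi(x_1))$.
Energy conservation gives $\|\mathsf P\psi^0\|_{L^2}\le C$ and
$\|\mathsf P\psi^1\|_{L^2}\le CN^{1/2}$. Letting $\mathsf P$ act on $\psi^0$ in the
cross terms, we get $\int\varphi\cdot(J_N-J_N^0)=O(N^{-1/2})$. So convergence fails
for $\psi$ as well. \qed

\appendix
\section{Potentials Vanishing at the Origin}\label{sec:zero}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Let $\widetilde V$ be a Gaussian with integral $b_0$. Define $\widetilde\cV$ and
$\widetilde\cE$ with $\widetilde V$ in place of $V$. It suffices to prove that, at
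all times,
\begin{equation}\label{compare}
|\cV-\widetilde\cV|\le C\nu^{1/5}.
\end{equation}
Indeed, Proposition \ref{prop:weak} for $\widetilde V$ then gives \eqref{weak} for
$V$ with the additional error $\nu^{1/5}$, which dominates $\mu^{1/3}$. As in
Section \ref{sec:weak}, this gives \eqref{key} with $\cL=0$ and the same additional
error. The proof of Theorem \ref{thm:main} then applies unchanged.

\emph{Step 1: crowded cells are rare.}
Put $\lambda=\nu^{2/5}$ and $M=\lambda/\mu\ge2$. Fix $\theta\in C_c^\infty$ with
$0\le\theta\le1$ and $\theta=1$ on $[0,1]^3$. For $i\in\mathbb Z^3$ let
\[
n_i=\sum_j\theta(x_j/R-i)^2,\qquad \Phi=\sum_i\big(\sqrt{n_i}-\sqrt M\big)_+^2 .
\]
The map $(x_1,\dots,x_N)\mapsto(\sqrt{n_i})_i\in\ell^2$ is $C/R$-Lipschitz. Hence
$|\nabla\sqrt\Phi|\le CR^{-1}\one(\Phi>0)$ almost everywhere.

Suppose that at least $M/2$ particles other than $x_j$ lie in the support of
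$\theta(\cdot/R-i)$. Let $\Lambda$ be a cube of side $CR$ around $Ri$, with $C$
large. For each of these particles $x_k$, it contains a ball of radius $cR$ on
which $V_R(\cdot-x_k)\ge cR^{-3}$. So the proof of Lemma \ref{lem:one} applies on
$\Lambda$ with $x_0=x_k$. Sum over $\lceil M/2\rceil$ of these particles, and use
$M\mu\le1$ and $M/(NR^3)=\lambda\hbar^2/R^2$. Summing then over $i$ and $j$, we
get the form inequality
\[
H\ge\gamma\sum_in_i\one(n_i>M)\ge\gamma\max\{\Phi,\one(\Phi>0)\},\qquad
\gamma=c\lambda\hbar^2/R^2 .
\]
Since $\|H\psi\|_{L^2}$ is conserved,
\begin{align*}
\gamma\,\E\Phi^2\le\langle\sqrt\Phi\psi,H\sqrt\Phi\psi\rangle
&=\re\langle\Phi\psi,H\psi\rangle+\frac{\hbar^2}2\E|\nabla\sqrt\Phi|^2\\
&\le E_2N(\E\Phi^2)^{1/2}+\frac{C\hbar^2N}{R^2\gamma}.
\end{align*}
Let $m_i\le n_i$ be the number of particles in the cell $R(i+[0,1)^3)$. We conclude
that
\begin{equation}\label{crowd}
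\frac1{N^2R^3}\,\E\sum_im_i^2\one(m_i>4M)\le\frac{16\,\E\Phi^2}{N^2R^3}
\le C\lambda^{-2}\nu=C\nu^{1/5}.
\end{equation}

\emph{Step 2: comparison.}
We have
\[
\cV-\widetilde\cV=\frac1{2N}\,\E\sum_{k\ge2}(V-\widetilde V)_R(x_{1k}).
\]
Call $k$ \emph{crowded} if its cell contains more than $4M$ of the points
$x_2,\dots,x_N$. By symmetry, the crowded terms are bounded by
\[
\frac C{N^2R^3}\,\E\sum_{i,i'}\Omega(i-i')\,m_im_{i'}\one(m_i>4M).
\]
When $m_i>4M$ we have $m_{i'}\le m_i+m_{i'}\one(m_{i'}>4M)$. So this is
$O(\nu^{1/5})$ by Young's inequality and \eqref{crowd}.

For the other terms, write $V-\widetilde V=\dv Y$ with $Y$ a Schwartz vector field.
Let $U=N^{-1}\sum_k|Y_R(x_{1k})|$, where the sum is over the $k$ that are not
crowded. Then $U\le CM/(NR^3)=C\lambda\ve^{-2}$. Also $\E U\le C\widetilde\cE$, by
\eqref{pairs} for $\widetilde V$. Being crowded does not depend on $x_1$, so we may
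integrate by parts in $x_1$. This bounds these terms by
\[
C\ve\,(\E U^2)^{1/2}\|\hbar\nabla_1\psi\|_{L^2}\le C(\lambda\widetilde\cE)^{1/2}.
\]
Hence $|\cV-\widetilde\cV|\le C\nu^{1/5}(1+\widetilde\cE^{1/2})$. Since
$\widetilde\cE\le C+|\cV-\widetilde\cV|$, \eqref{compare} follows.
\end{proof}

\end{document}
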